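\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]

\newcommand{\PENT}{\mathop{\mathrm{PENT}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\spn}[1]{\langle #1 \rangle}

\begin{document}
\title[Pentagonal geometries with arbitrary block size]
{Pentagonal geometries with arbitrary block size and prescribed deficiency graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{05B25, 51E12, 05B05}
\keywords{pentagonal geometry, deficiency graph, group divisible design, Steiner system}

\begin{abstract}
In a pentagonal geometry PENT($k$, $r$) each line has $k$ points, each point is on $r$ lines,
two points are on at most one line, and the points not collinear with any given point form a line.
The non-collinear pairs are the edges of the deficiency graph.

For every $k \ge 3$ and every admissible $r \ge \max(k^{3000}, c)$, where $c$ is an absolute constant,
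we determine exactly which graphs are deficiency graphs of a PENT($k$, $r$).
In particular, for all such $r$ there is a PENT($k$, $r$) with connected deficiency graph,
and we characterize the possible numbers of opposite line pairs.
The main step is a theorem on decomposing dense graphs into complete graphs $K_k$
in which all bounds are polynomial in $k$.
It also gives a polynomial bound in Wilson's existence theorem for Steiner systems $S(2,k,v)$.
For block size 3 we obtain the whole spectrum: a PENT(3, $r$) with connected deficiency graph exists
if and only if $r \equiv 0$ or $1 \pmod 3$ and $r \notin \{4,6,7\}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A {\em pentagonal geometry} $\PENT(k,r)$ is a partial linear space with $k$ points on each line and
$r$ lines through each point in which, for every point $x$, the points not collinear with $x$ make up a line,
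the {\em opposite line} $x^\mathrm{opp}$.
We treat lines as sets of points and also call them blocks, and we assume throughout that $k \ge 3$.
Two lines form an {\em opposite line pair} if each is opposite to all the points of the other.
The {\em deficiency graph} joins two points when they are not collinear.
These geometries are due to Ball, Bamberg, Devillers \& Stokes \cite{BBDS}, from whom we take two lemmas.

\begin{lemma}\label{lem:count}
A $\PENT(k,r)$ has $v = (k-1)r + k + 1$ points. Moreover, $k$ divides $r(r-1)$, and either $r = 1$ or $r \ge k$.
\end{lemma}
\begin{proof}
See \cite[Lemmas 2.1 and 2.2]{BBDS}.
\end{proof}
We call $r$ {\em admissible} when $k$ divides $r(r-1)$.

\begin{lemma}\label{lem:def}
The deficiency graph of a $\PENT(k,r)$ is $k$-regular. It has one component $K_{k,k}$ for each opposite line pair,
and its other components have girth at least $5$.
\end{lemma}
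\begin{proof}
See \cite[Lemma 2.5]{BBDS}.
\end{proof}

Previous existence results concern small block sizes.
The spectrum for $k = 3$ was found by Griggs \& Stokes \cite{GS}, and the spectrum without opposite line pairs
by Forbes, Griggs \& Stokes \cite{FGS}.
For $k = 4$, Forbes \cite{F} constructed geometries without opposite line pairs for all admissible $r$ outside a short list,
and geometries with exactly $j$ such pairs for all admissible $r$ that are large in terms of $j$.
Forbes \& Rutherford \cite{FR2} shortened the list, and for $k = 5$ they obtained geometries without opposite line pairs
for all admissible $r \ge 200000$.
These results come from filling the groups of a group divisible design, which gives a disconnected deficiency graph.
According to the lists in \cite{FR1,FR2}, the only infinite family with connected deficiency graphs is
the $\PENT(3,6m+3)$, $m \ge 5$, of \cite[Theorem 2.1]{F}; for $k \ge 4$ there are finitely many examples, and for $k > 7$ there are none.
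The cyclic and reverse geometries recently studied by Erskine \& Griggs \cite{EG} are partitioned into opposite line pairs.

Section~\ref{sec:three} completes the case $k = 3$.
Theorem~\ref{thm:three} shows that a connected deficiency graph is possible for every admissible $r$ other than 4, 6 and 7.

Sections~\ref{sec:dense} and \ref{sec:general} treat all block sizes together.
Our main result, Theorem~\ref{thm:main}, is that the conditions of Lemmas~\ref{lem:count} and \ref{lem:def}
are sufficient as soon as $r \ge \max(k^{3000}, c)$, where $c$ is an absolute constant:
{\em every} graph that they allow is a deficiency graph.
Theorem~\ref{thm:olp} gives the consequences for connectedness and for opposite line pairs.
By Lemma~\ref{lem:count} the bound on $r$ must grow at least linearly in $k$, so it is best possible apart from the values of the constants.

The corresponding statement with an unspecified bound $r_0(k)$ can be deduced from the general theory of
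decompositions of dense graphs \cite{BKLO,GKLO,K1}, although we have not seen this noted.
The polynomial bound needs a new argument, and as far as we know it is new even for Steiner systems $S(2,k,v)$.
Wilson \cite{W} proved that these exist for all large $v$ satisfying the divisibility conditions.
Explicit bounds were given by Chang \cite{C}, and the best that we know of is Keevash's \cite{K2}, which is $\exp(O(k^7 \log k))$.
Theorem~\ref{thm:dense} replaces it by $\max(k^{3000}, c)$.

We finish this section with the tools that we quote.
A {\em $k$-GDD} (group divisible design) is a set of points, partitioned into {\em groups}, with a collection of $k$-subsets, the {\em blocks},
that cover each pair of points from different groups once and cover no other pair.
Its {\em type} lists the group sizes in exponential notation.

\begin{lemma}\label{lem:CHR}
If $g > 0$ and $h$ are even and $0 \le h \le 2g$, there is a $3$-$\mathrm{GDD}$ of type $g^3 h^1$.
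\end{lemma}
\begin{proof}
See \cite{CHR}. For $h = 0$ use a Latin square.
\end{proof}

\begin{lemma}\label{lem:Beth}
There is an absolute constant $n_0$ such that a $k$-$\mathrm{GDD}$ of type $n^k$ exists whenever $n \ge \max(k^{15}, n_0)$.
\end{lemma}
\begin{proof}
Beth \cite{B} showed that there are at least $n^{1/14.8}$ mutually orthogonal Latin squares of side $n$ for all large $n$,
and $k - 2$ of them give the design.
\end{proof}

\begin{lemma}\label{lem:LLL}
Consider finitely many events, each determined by a non-empty set of variables from a family of independent random variables.
Suppose that for each event $A$, the events sharing a variable with $A$, including $A$, have probabilities with sum at most $1/4$.
Then with positive probability none of the events occurs.
\end{lemma}
\begin{proof}
Apply the Lov\'asz Local Lemma \cite[Lemma 5.1.1]{AS} with weights $2\Pr(A)$.
\end{proof}

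\section{Block size 3}\label{sec:three}
A $\PENT(3,r)$ has $v = 2r+4$ points, and $r$ is admissible exactly when $v \equiv 0$ or $4 \pmod 6$.
Call the geometry {\em good} if its deficiency graph is connected, has no bridge and has girth at least 5.

\begin{lemma}\label{lem:small}
There is a good geometry on $v$ points for $v = 10$, for $v = 78$, and for all $v \equiv 0$ or $4 \pmod 6$ with $22 \le v \le 70$.
\end{lemma}
\begin{proof}
For $v \neq 78$, \cite[Lemma 4.1]{FR2} provides a geometry whose deficiency graph is a generalized Petersen graph of girth at least 5.
Such graphs are connected and have no bridge.

For $v = 78$ we adapt the construction of \cite[Theorem 2.1]{F}.
Take the points $x_j$, $x \in Z_{39}$, $j \in \{0,1\}$, and develop the following blocks under $x_j \mapsto (x+1)_j$:
\begin{gather*}
\{0_0, 1_1, (-1)_1\}, \\
\{0_1, d_0, (-d)_0\}, \quad d = 2, 4, 5, 7, 8, 10, 11, 12, 14, 15, 16, 17, 18, 19,\\
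\{0_0, 3_1, 13_1\},~ \{0_0, 6_1, 26_1\},~ \{0_0, 9_1, 30_1\},~ \{0_0, 33_1, 36_1\},\\
\{0_0, 6_0, 18_0\},~ \{0_1, 4_1, 15_1\},~ \{0_1, 5_1, 17_1\},~ \{0_1, 6_1, 14_1\},~ \{0_1, 7_1, 16_1\},\\
\{0_0, 13_0, 26_0\},~ \{0_1, 13_1, 26_1\}.
\end{gather*}
The last two orbits have length 13.
Every pair is covered once, except for the translates of $\{0_0, 0_1\}$, $\{0_0, 2_0\}$ and $\{0_1, 1_1\}$.
These form a generalized Petersen graph of girth 5, and the first two base blocks are $(0_1)^\mathrm{opp}$ and $(0_0)^\mathrm{opp}$.
\end{proof}

The next lemma uses the standard device of switching cycles in a triple system to link the geometries placed on different groups.

\begin{lemma}\label{lem:join}
Suppose there is a good geometry on $g \ge 22$ points.
Let $h = 0$, or let $10 \le h \le 2g - 16$ and suppose there is a good geometry on $h$ points.
Then there is a good geometry on $3g + h$ points.
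\end{lemma}
\begin{proof}
Take a 3-GDD with groups $G_0$ of size $h$ and $G_1$, $G_2$, $G_3$ of size $g$.
Counting the pairs at a point of $G_1 \cup G_2 \cup G_3$ shows that it is in $g - h/2 \ge 8$ blocks that miss $G_0$,
and in $h/2$ blocks that meet both $G_0$ and a specified one of the other two groups.

We modify the set of triples by {\em joining} $A$ to $B$ for $(A,B) = (G_0,G_1)$, $(G_1,G_2)$, $(G_2,G_3)$ in turn, omitting the first if $h = 0$.
Each join {\em marks} six previously unmarked points in each of $A$ and $B$.
It alters only triples that contain a newly marked point, and it changes the set of covered pairs only among the newly marked points.
Hence an unmarked point is always collinear with precisely the points outside its group.

To join $A$ to $B$, first choose two triples $\{a, \bar b, \gamma\}$ and $\{\bar a, b, \gamma\}$ with
$a, b \in A$ and $\bar a, \bar b \in B$ unmarked.
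For $(G_0,G_1)$ any $\gamma \in G_2$ will serve.
Otherwise let $\gamma$ be an unmarked point of the third group of size $g$.
At most six of the original blocks through $\gamma$ that miss $G_0$ contain a marked point, so at least two are suitable.

Let $\Gamma(a,\bar a)$ be the graph with an edge $yz$ for each triple $\{a,y,z\}$ or $\{\bar a,y,z\}$ other than the triple through both $a$ and $\bar a$.
It is a disjoint union of cycles and paths, and the ends of the paths are the points of $(A \cup B) \setminus \{a, \bar a\}$.
An end in $A$ is on an edge arising from $\bar a$, and an end in $B$ is on an edge arising from $a$.
One of the paths is $b \gamma \bar b$.
Define $\Gamma(b,\bar b)$ similarly; it contains the path $a \gamma \bar a$.

We choose two further paths of $\Gamma(a,\bar a)$ whose ends are $\beta, \beta' \in A$ and $\bar\beta, \bar\beta' \in B$,
and then two further paths of $\Gamma(b,\bar b)$ whose ends are $\alpha, \alpha' \in A$ and $\bar\alpha, \bar\alpha' \in B$,
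so that these eight points are distinct and unmarked.
To see that this is possible, suppose that $f_A$ points of $A$ and $f_B$ points of $B$ must be avoided as ends.
Discard the paths that end at these points, and the path through $\gamma$.
At least $|A| - 2 - 2f_A - f_B$ ends remain in $A$, and at least $|B| - 2 - 2f_B - f_A$ remain in $B$.
We have $f_A, f_B \le 2$ for $(G_0,G_1)$, and $f_A \le 8$, $f_B \le 2$ otherwise, so at least two ends remain in each group.
Therefore we can find either two paths from $A$ to $B$, or a path with both ends in $A$ and a path with both ends in $B$.

Mark the twelve named points of $A \cup B$ and perform the following operations.
\begin{enumerate}
\item[(i)] Add $\{a,\beta,\beta'\}$ and $\{\bar a,\bar\beta,\bar\beta'\}$. Interchange $a$ and $\bar a$ in these triples and in
the triples belonging to the two chosen paths of $\Gamma(a,\bar a)$.
\item[(ii)] Add $\{b,\alpha,\alpha'\}$ and $\{\bar b,\bar\alpha,\bar\alpha'\}$. Interchange $b$ and $\bar b$ in these triples and in
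the triples belonging to the two chosen paths of $\Gamma(b,\bar b)$.
\item[(iii)] Replace $\{a, \bar b, \gamma\}$ and $\{\bar a, b, \gamma\}$ by $\{a, b, \gamma\}$ and $\{\bar a, \bar b, \gamma\}$.
\end{enumerate}
The operations affect disjoint sets of triples, because only the two triples removed in (iii) meet both $\{a,\bar a\}$ and $\{b,\bar b\}$.
In (i) each point of the two paths occurs once with $a$ and once with $\bar a$, so the interchange preserves the set of covered pairs;
the same applies to (ii).
Thus the join covers $ab$, $\bar a \bar b$ and the pairs in the four added triples, and it uncovers $a \bar b$ and $\bar a b$.
It also creates the triples
\begin{equation}\label{eqn:newopp}
\{\bar b,\alpha,\alpha'\},~~ \{\bar a,\beta,\beta'\},~~ \{b,\bar\alpha,\bar\alpha'\},~~ \{a,\bar\beta,\bar\beta'\},
\end{equation}
which later joins do not disturb.

Now place a good geometry on each group so that each set of six points marked together satisfies
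$a^\mathrm{opp} = \{b,\alpha,\alpha'\}$ and $b^\mathrm{opp} = \{a,\beta,\beta'\}$, or the same with bars.
For $G_1$ and $G_2$ this may require two edges of the deficiency graph at distance at least 3.
They exist: at most 14 vertices lie within distance 2 of a given edge, and at most 16 edges leave this set,
so the remaining $g - 14 \ge 8$ vertices of degree 3 span an edge.
Add all the lines of these geometries except the specified opposite lines.

The uncovered pairs now form the cubic graph obtained from the separate deficiency graphs by replacing
$ab$, $\bar a \bar b$ with $a \bar b$, $\bar a b$ for each join.
The neighbourhoods of $a$, $b$, $\bar a$, $\bar b$ are the triples (\ref{eqn:newopp}), and all other neighbourhoods are unchanged.
So we have a pentagonal geometry.
Each replacement turns two disjoint connected bridgeless graphs of girth at least 5 into one such graph, and so the geometry is good.
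\end{proof}

\begin{theorem}\label{thm:three}
A $\PENT(3,r)$ with connected deficiency graph exists if and only if $r \equiv 0$ or $1 \pmod 3$ and $r \notin \{4,6,7\}$.
\end{theorem}
\begin{proof}
There is no $\PENT(3,4)$ or $\PENT(3,6)$, and every $\PENT(3,7)$ has an opposite line pair; see \cite{BBDS} or \cite{FGS}.
The $\PENT(3,1)$ has deficiency graph $K_{3,3}$.
By Lemma~\ref{lem:small} it remains to construct good geometries for $v \ge 72$, $v \neq 78$, $v \equiv 0$ or $4 \pmod 6$.
For $v \le 102$ apply Lemma~\ref{lem:join} as follows.
\[
\begin{array}{c|cccccccccc}
v & 72 & 76 & 82 & 84 & 88 & 90 & 94 & 96 & 100 & 102\\ \hline
g & 24 & 22 & 24 & 28 & 22 & 22 & 24 & 24 & 24 & 24\\
h & 0 & 10 & 10 & 0 & 22 & 24 & 22 & 24 & 28 & 30
\end{array}
\]
For $v \ge 106$ take the largest $g \equiv 0$ or $4 \pmod 6$ with $3g \le v - 22$.
Then $g \ge 28$ and $h = v - 3g \in \{22, 24, 28, 30\}$, and Lemma~\ref{lem:join} applies by induction.
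\end{proof}

\section{Decompositions of dense graphs}\label{sec:dense}
A {\em clique} will always be a copy of $K_k$.
A {\em packing} of a graph is a set of edge-disjoint cliques in it, also called blocks, and the uncovered edges form the {\em leave}.
A {\em decomposition} is a packing with empty leave.
A graph is {\em divisible} if $k-1$ divides all its degrees and $\binom{k}{2}$ divides its number of edges.
Removing a clique preserves divisibility.
From now on
\[ \kappa = \max(k^{15}, n_0), \]
with $n_0$ as in Lemma~\ref{lem:Beth}.

We shall decompose a dense divisible graph by covering most of its edges and absorbing the rest into an algebraic template.
This plan is Keevash's \cite{K1}.
The gadget in Step 1 of Lemma~\ref{lem:absorb} is a relative of the transformers of Barber, K\"uhn, Lo \& Osthus \cite{BKLO},
and the clearing of a vertex set in Theorem~\ref{thm:dense} resembles the cover down step of \cite{BKLO,GKLO}.
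Two features keep our bounds polynomial.
The approximate decompositions are built from group divisible designs instead of by a random process.
Also, each clique that we borrow from the template lies in an affine subspace of dimension at most 3, whatever the value of $k$.

\begin{lemma}\label{lem:GDD}
If $z \ge \kappa$ and $j \ge 1$, the complete multipartite graph with $k^j$ parts of size $z$ has a decomposition.
The decomposition can be chosen to contain any given clique of the graph.
\end{lemma}
\begin{proof}
Divide the parts into $k$ classes of $k^{j-1}$ parts.
Cover the edges between the classes by Lemma~\ref{lem:Beth}, and the edges within each class by induction.
The automorphism group of the graph is transitive on its cliques.
\end{proof}

If we delete a vertex from a packing, together with the blocks through it, each remaining degree in the leave grows by less than $k$.
We use this in the next two proofs.

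\begin{lemma}\label{lem:pack}
For every $n$, the graph $K_n$ has a packing whose leave has maximum degree at most $\kappa\sqrt{n}$.
\end{lemma}
\begin{proof}
If $n \le \kappa^2$, use the empty packing.
Otherwise choose $j$ with $k^j \le \sqrt{n} < k^{j+1}$ and put $z = \lceil n/k^j \rceil$, so that $\kappa \le z \le k\sqrt{n} + 1$.
Take the decomposition of Lemma~\ref{lem:GDD} and delete $k^j z - n < \sqrt{n}$ vertices.
The leave has maximum degree at most $2k\sqrt{n}$.
\end{proof}

\begin{lemma}\label{lem:hole}
Let $P$ and $R$ be disjoint sets with $|P| = N \ge \kappa^4$ and $|R| \le N/k$.
The graph of all pairs in $P \cup R$ that are not contained in $R$ has a packing whose leave has maximum degree at most $\kappa^2 N^{3/4}$.
\end{lemma}
\begin{proof}
Choose a prime $p$ with $2\sqrt{N} \le p \le 4\sqrt{N}$ and let $h = \lceil N/((k-1)p) \rceil$.
Then $h \ge \kappa$, $(k-1)h \le p$ and $hp \ge |R|$.
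Add fewer than $(k-1)p$ vertices to $P$ and identify the result, $P'$, with the union of $(k-1)h$ vertical lines of the affine plane of order $p$.
Add fewer than $h$ vertices to $R$ so that it splits into at most $p$ sets $R_t$ of size $h$,
and assign to each $R_t$ its own non-vertical parallel class.

For each line in the class of $R_t$, split its points in $P'$ into $k-1$ sets of size $h$.
Place a $k$-GDD of type $h^k$ on these sets and $R_t$, and pack each of the $k-1$ sets by Lemma~\ref{lem:pack}.
For every other line, pack its points in $P'$ by Lemma~\ref{lem:pack}.
All pairs between $P'$ and the $R_t$ are covered, and the leave has maximum degree at most $(p+1)\kappa\sqrt{p}$.
Deleting the added vertices increases this by at most $k^2 p$, and the total is at most $\kappa^2 N^{3/4}$.
\end{proof}

We now define the template.
Let $m = k^3$, let $q$ be a prime with $m \le q \le 2m$, and let $I = \{0, 1, \dots, m-1\} \subseteq \F_q$.
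Note that $q^4 \le \kappa$.
Let $n$ and $z$ be positive integers with $\kappa \le z \le \kappa^2/m$, and put $M = q^n$.
A {\em site} is an element $(i,x)$ of $I \times \F_q^n$, and $i$ is its {\em colour}.
Replace each site by a {\em cell} of $z$ vertices.
Let $W$ be the set of all these vertices and $P_i$ the set of those of colour $i$.

For $x, y \in \F_q^n$, the sites $(i, x + iy)$, $i \in I$, form a {\em track}.
There are $M^2$ tracks, $M$ through each site, and two sites of different colours are on exactly one track.
We also regard a track as the complete $m$-partite graph whose parts are its cells.
It has at most $\kappa^2$ vertices, and it has a decomposition by Lemma~\ref{lem:GDD}.

\begin{lemma}\label{lem:absorb}
Let $1 \le \delta \le M/\kappa^7$.
Suppose that each track is declared live or dead, with at most $\delta$ dead tracks through any site.
Let $L$ be a divisible graph on $W$ with maximum degree at most $\delta$, having no edge inside a cell and no edge in a live track.
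Then the union of $L$ and the live tracks has a decomposition.
\end{lemma}
\begin{proof}
We call the vertices of $L$ {\em roots}, and we identify a graph with the formal sum of its edges.

\medskip\noindent{\bf Step 1: an identity.}
Using new vertices, not in $W$, we construct {\em negative} and {\em positive} cliques such that
\begin{equation}\label{eqn:identity}
L + \sum (\text{negative cliques}) = \sum (\text{positive cliques}).
\end{equation}

List each root $x$ exactly $\deg_L(x)/(k-1)$ times.
The list has length $2|E(L)|/(k-1)$, a multiple of $k$, so we can cut it into $k$-tuples.
For each $k$-tuple take a $k \times (k-1)$ array of new vertices.
Its {\em columns} are negative cliques.
Its $i$-th row together with the $i$-th root of the tuple is a positive clique.
Let $L^+$ be the sum of $L$ and all the columns, and let $L^-$ be the sum of these positive cliques.
The graphs $L^+$ and $L^-$ are simple and edge-disjoint, each has $k|E(L)|$ edges, and they have the same degree at every vertex.
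So their edges can be partitioned into closed trails $x_1 x_2 \dots x_{2h}$, $h \ge 2$, in which
$x_t x_{t+1}$ is in $L^+$ for odd $t$ and in $L^-$ for even $t$. (Subscripts are modulo $2h$.)

Write $[a,b,c,d] = ab - bc + cd - da$.
We call this a {\em square} with {\em corners} $a$, $b$, $c$, $d$ and {\em minus sides} $bc$ and $da$.
Its negative is the square $[b,c,d,a]$.
For each trail take new vertices $y_1, \dots, y_{2h}$. Then
\begin{align*}
\sum_{t=1}^{2h} (-1)^{t+1} x_t x_{t+1} = &\sum_{t=1}^{2h} (-1)^{t+1} [x_t, x_{t+1}, y_{t+1}, y_t]\\
 &+ \sum_{t=1}^{h-1} (-1)^{t} [y_t, y_{t+1}, y_{2h-t}, y_{2h+1-t}],
\end{align*}
because each edge on the right that contains some $y_t$ occurs exactly twice, with opposite signs.
Thus $L^+ - L^-$ is a sum of at most $3k|E(L)|$ squares.
The minus sides are the edges of $L^-$ and the edges containing some $y_t$, and each is a minus side of exactly one square.
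Observe that
\begin{enumerate}
\item[($*$)] no minus side joins two roots or two vertices of the same column, and no vertex is joined by minus sides to two roots.
\end{enumerate}

For each square $[a,b,c,d]$ take new vertices $w_{ij}$, $0 \le i, j \le k-2$, $(i,j) \neq (0,0)$.
Let $X_i = \{w_{ij} : 0 \le j \le k-2\}$ with $b$ in place of $w_{00}$, and let $Y_j = \{w_{ij} : 0 \le i \le k-2\}$ with $d$ in place of $w_{00}$.
Declare the cliques on $X_i \cup \{a\}$ and $Y_j \cup \{c\}$ positive, and those on $X_i \cup \{c\}$ and $Y_j \cup \{a\}$ negative.
The positive ones minus the negative ones sum to $[a,b,c,d]$. This gives (\ref{eqn:identity}).

\medskip\noindent{\bf Step 2: a linear model.}
We give each new vertex a colour in $I$.
Divide $I$ into $k^2$ intervals of length $k$.
For each array, colour the columns in increasing order with $k-1$ different intervals that avoid the colours of its $k$-tuple of roots.
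Colour the $y_t$ one at a time so that each differs from its neighbours in the squares, of which there are at most four.
For each square choose $2k-3$ consecutive colours $s, s+1, \dots, s+2k-4$ that avoid the colours of the corners,
as we may since $m \ge 5(2k-3)$, and give $w_{ij}$ the colour $s+i+j$.
The vertices of each negative clique now have distinct colours.

Let $E = E_0 \oplus E_1$ be a vector space over $\F_q$, where $E_0$ has the sites as a basis and $E_1$ has a basis of {\em generators}, introduced below.
We assign a vector to each vertex, and we define linear functionals $\sigma$ and $\chi$ on $E$.
\begin{enumerate}
\item[(i)] The vector of a root is its site. On a site of colour $i$, $(\sigma,\chi) = (1,i)$.
\item[(ii)] Each $y_t$ has its own generator as its vector. If the colour is $i$, then $(\sigma,\chi) = (1,i)$.
\item[(iii)] A column with colours $s, \dots, s+k-1$ has its own generators $g$, $g'$, with $(\sigma,\chi) = (1,s)$, $(0,1)$ respectively.
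Its vertices have the vectors $g + ig'$, $0 \le i < k$.
\item[(iv)] A square with $s$ as above has its own generators $g_0$, $g_1$, $g_2$, $g_3$, with $(\sigma,\chi) = (1,s)$, $(0,1)$, $(0,1)$, $(0,0)$ respectively.
The vector of $w_{ij}$ is $g_0 + ig_1 + jg_2 + ijg_3$.
\end{enumerate}
So a vertex of colour $i$ always has $(\sigma,\chi) = (1,i)$.
Writing vertices for their vectors, we attach a subspace $U_Q$ to each negative clique $Q$.
For a column, $U_Q = \spn{g,g'}$. For $Q = X_i \cup \{c\}$ and $Q = Y_j \cup \{a\}$ respectively,
\[ U_Q = \spn{g_0 + ig_1,\, g_2 + ig_3} \oplus \spn{A_Q}, \qquad U_Q = \spn{g_0 + jg_2,\, g_1 + jg_3} \oplus \spn{A_Q}, \]
where $A_Q$ is the set of corners in $Q$, which is a single corner or a minus side.
We claim the following.
\begin{enumerate}
\item[(a)] $U_Q$ contains the vectors of $Q$, has dimension at most 4, and is mapped onto $\F_q^2$ by $(\sigma,\chi)$.
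It is spanned by $U_Q \cap E_1$ and at most one site.
\item[(b)] $\dim (U_Q \cap U_{Q'}) \le 1$ for distinct negative cliques $Q$ and $Q'$.
\end{enumerate}
Part (a) is immediate from the definitions and ($*$).

For (b), suppose first that $Q$ and $Q'$ come from the same square.
Its corners have independent vectors, since two of them can be roots only if they form an edge of $L$, and then their sites differ.
The first summands for two different $X_i$ meet trivially, so the intersection is $\spn{c}$; for two different $Y_j$ it is $\spn{a}$.
For an $X_i$ and a $Y_j$ the first summands are distinct and the second summands meet trivially.

Suppose next that they come from different squares. Then $U_Q \cap U_{Q'} = \spn{A_Q} \cap \spn{A_{Q'}}$,
which has dimension 2 only if $A_Q$ and $A_{Q'}$ are minus sides with the same span.
The subspaces spanned by the individual sites, the individual $y_t$ and the individual columns are independent,
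and by ($*$) the ends of a minus side lie in two different ones.
As $\sigma = 1$ on both ends, the span of a minus side determines the vectors of its ends.
Distinct vertices have the same vector only if they are roots in one cell, so by ($*$) the span determines the minus side, and hence the square.
This is a contradiction.
Finally, the subspace of a column meets that of another column trivially, and by ($*$) it does not contain the span of a minus side.
This proves (b).

We also need some counts.
A square has $2k-2$ negative cliques.
A vertex of $L^+$ of degree $t$ is a corner of $2t$ squares, and each $y_t$ is a corner of at most four.
Say that $Q$ {\em uses} the generators and the site, if any, that occur in the vectors of $U_Q$.
Then $Q$ uses at most 8 generators, a generator is used by at most $4k^3 \le \kappa$ negative cliques,
and a site is used by at most $4kz\delta \le \kappa^3\delta$.
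The number of negative cliques is at most $6k^2|E(L)| \le 3k^2 mzM\delta \le \kappa^3 M \delta$.

\medskip\noindent{\bf Step 3: a random embedding.}
Define a linear map $\varphi : E \to \F_q^n$ by sending each site $(i,x)$ to $x$ and the generators to independent uniformly random vectors.
A {\em frame} of $Q$ is a pair $(e,f)$ of vectors in $U_Q$ on which $(\sigma,\chi)$ takes the values $(1,0)$ and $(0,1)$.
By (a), $Q$ has at most $q^4 \le \kappa$ frames.
A frame determines the track $\{(i, \varphi(e) + i\varphi(f)) : i \in I\}$, and we call these the tracks of $Q$.
We show that, with positive probability, all tracks of negative cliques are live and no two negative cliques have a track in common.

If $\spn{e,f} \cap E_0 = 0$, the track of $(e,f)$ is uniformly distributed over all tracks.
Otherwise $\spn{e,f}$ contains the site used by $Q$, and $f \notin E_0$, so the track is uniformly distributed over the tracks through that site.
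There are at most $\delta M$ dead tracks altogether.
In both cases, therefore, the track is dead with probability at most $\delta/M$.

Let $(e,f)$ and $(e',f')$ be frames of distinct negative cliques $Q$ and $Q'$.
If $Q$ and $Q'$ use no common generator or site, the two tracks are independent, and they coincide with probability at most $1/M^2$.
We claim that in every case they coincide with probability at most $1/M$.
They coincide only if $\varphi(e-e') = \varphi(f-f') = 0$, so the claim holds unless $e - e'$ and $f - f'$ both lie in $E_0$.
In that event $\spn{e,f}$ and $\spn{e',f'}$ have the same projection $T$ on $E_1$.
By (a), $T \subseteq U_Q \cap U_{Q'}$, so $\dim T \le 1$ by (b).
Hence $\spn{e,f}$ contains a site, $e + if$ say, and then $e' + if'$ lies in $E_0$ and is also a site of colour $i$.
If these sites were equal, $\spn{e,f}$ and $\spn{e',f'}$ would both be spanned by this site and $T$, contrary to (b).
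So the tracks pass through different sites of the same colour and never coincide. This proves the claim.

Take one bad event for each $Q$, that it has a dead track, and one for each pair $Q \neq Q'$, that they have a common track.
The bad events involving a given $Q$ have probabilities with sum at most
\[ \frac{\kappa\delta}{M} + \frac{\kappa^2(8\kappa + \kappa^3\delta)}{M} + \frac{\kappa^2 \cdot \kappa^3 M\delta}{M^2} \le \frac{4\kappa^5\delta}{M}. \]
Each bad event depends on at most 16 generators, and each generator is used by at most $\kappa$ cliques.
Since $64\kappa^6\delta/M \le 1/4$, Lemma~\ref{lem:LLL} gives a $\varphi$ for which no bad event occurs.

\medskip\noindent{\bf Step 4: the decomposition.}
Leave the roots where they are, and map each new vertex $w$ to a vertex in the cell of the site $(\chi(w), \varphi(w))$.
For a negative clique $Q$ let
\[ F_Q = \{(\chi(u), \varphi(u)) : u \in U_Q,~ \sigma(u) = 1,~ \chi(u) \in I\}. \]
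By (a), $F_Q$ has the same number of sites of each colour.
The tracks of $Q$ lie in $F_Q$, and any two sites of $F_Q$ with different colours are on one of them.
So the union of the tracks of $Q$ is a complete $m$-partite graph with equal parts of size at least $z$.
The image of $Q$ is a clique in this graph, since its colours are distinct.
By Lemma~\ref{lem:GDD}, the rest of the graph has a decomposition.

These graphs are edge-disjoint from one another and from $L$.
Hence the left side of (\ref{eqn:identity}) is mapped to a graph without loops or repeated edges.
The right side has the same image, so the positive cliques are mapped to a decomposition of the union of $L$ and the images of the negative cliques.
Lemma~\ref{lem:GDD} decomposes each live track that has not been used, and the proof is complete.
\end{proof}

\begin{theorem}\label{thm:dense}
Let $G$ be a divisible graph on $v \ge \kappa^{200}$ vertices whose complement has maximum degree at most $v/\kappa^{50}$.
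Then $G$ has a decomposition.
In particular, a Steiner system $S(2,k,v)$ exists whenever $v \ge \kappa^{200}$, $k-1$ divides $v-1$ and $k(k-1)$ divides $v(v-1)$.
\end{theorem}
\begin{proof}
Put $\Delta = v/\kappa^{50}$, so that $\Delta \ge v^{3/4}$.

\medskip\noindent{\bf Step 1: cutting $K_v$ into pieces.}
Choose $n$ with $m\kappa q^n \le v < m\kappa q^{n+1}$, and let $M = q^n$ and $z = \lfloor v/(mM) \rfloor$.
Then $\kappa \le z < q\kappa \le \kappa^2/m$ and $M \ge v/\kappa^2$.
Form the template on $W$ and add a set $R$ of $v - |W|$ further vertices.
Each $P_i$ has $N = zM$ vertices, and $|R| < mM \le N/k$; thus $N \ge v/(2m)$.
We regard each vertex of $R$ as a cell on its own, and we write $C_x$ for the cell containing a vertex $x$.

Pack each $P_i \cup R$ by Lemma~\ref{lem:hole} and pack $R$ by Lemma~\ref{lem:pack}.
The blocks of these packings and the tracks will be called {\em pieces}.
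The pieces are edge-disjoint and each has a decomposition.
Each has at most $\kappa^2$ vertices and meets at most $m$ cells.
The pairs in no piece form a graph $L_0$ of maximum degree at most $m\kappa^2 N^{3/4} + \kappa\sqrt{v} \le \kappa^3\Delta$.
Moreover,
\begin{enumerate}
\item[($**$)] two pieces containing a vertex $x$ have no common vertex outside $C_x$.
\end{enumerate}
This is clear for two blocks or two tracks.
For a block and a track, note that if $x \in P_i$, then the block lies in $P_i \cup R$, which the track meets only in $C_x$.

\medskip\noindent{\bf Step 2: placing $G$.}
Identify $V(G)$ with $W \cup R$ by a uniformly random bijection.
Declare a piece {\em live} if all its edges are in $G$, and {\em dead} otherwise.
Fix a vertex $x$ and let $t = \lceil 6\kappa^2\Delta \rceil \le v/4$.
At most $\kappa^2\Delta$ pieces contain a non-edge of $G$ that meets $C_x$.
If $t$ other pieces through $x$ are dead, then by ($**$) they contain $t$ disjoint non-edges that avoid $C_x$.
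Again by ($**$), these are chosen from a fixed set of at most $v\kappa^2/2$ pairs.
Exposing the bijection one vertex at a time shows that $t$ given disjoint pairs are all non-edges with probability at most $(2\Delta/v)^t$.
So the probability that there are $t$ such pieces is at most
\[ \left(\frac{e v\kappa^2}{2t}\right)^t \left(\frac{2\Delta}{v}\right)^t \le \left(\frac{e}{6}\right)^t < \frac{1}{v}. \]
We may therefore fix a bijection for which each vertex is in at most $\kappa^2\Delta + t \le \kappa^3\Delta$ dead pieces.

\medskip\noindent{\bf Step 3: clearing $R$ and the cells.}
We shall {\em kill} some further pieces, that is, declare them dead, and use some of their edges in {\em finished} cliques.
At any time, $L$ denotes the graph of those edges of $G$ that are in no live piece and no finished clique.
It is always divisible.
The {\em load} of a cell is the number of dead pieces that meet it.

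There are three stages. They remove from $L$, in this order, the edges inside $R$, the edges between $R$ and $W$, and the edges inside cells.
Let $\lambda$ be $\kappa^5\Delta$, $\kappa^{16}\Delta$ and $\kappa^{27}\Delta$ in the respective stages.
We show that if all loads are at most $\lambda$ when a stage starts, then it can be carried out with all loads remaining at most $\kappa^{11}\lambda$.
The hypothesis holds for the first stage by Step 2.
It implies that, at the start of the stage, $L$ has maximum degree at most $\kappa^3\Delta + \kappa^2\lambda \le 2\kappa^2\lambda$.

Call a cell {\em heavy} if its current load exceeds $\kappa^{10}\lambda$.
A piece containing $x$ is {\em usable at $x$} if it is live and meets no heavy cell other than $C_x$.
A vertex $y$ is {\em available to $x$} if the pair $xy$ is an edge of a piece that is usable at $x$.
Each stage consists of rounds, as follows.

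In the first and third stages, a round deals with one edge $xx'$ of $L$ of the relevant kind, and $x$, $x'$ are its {\em anchors}.
Choose $w_1, \dots, w_{k-2} \in W$ in turn, with distinct colours that differ from any colour of the anchors,
so that each $w_j$ is available to $x$, to $x'$ and to $w_1, \dots, w_{j-1}$.
Kill the pieces that contain the edges of the clique on $\{x, x', w_1, \dots, w_{k-2}\}$ other than $xx'$, and make this clique finished.

At the start of the second stage, the neighbours in $L$ of each $\rho \in R$ lie in $W$, and their number is a multiple of $k-1$.
Split them into sets $\{s_1, \dots, s_{k-1}\}$.
A round deals with one such set, and its anchors are $\rho, s_1, \dots, s_{k-1}$.
Fix $k-2$ colours that do not occur among the $s_i$.
For $j = 1, \dots, k-2$ in turn, choose a block $\{\rho, w_{1j}, \dots, w_{k-1,j}\}$ that is usable at $\rho$,
with the $w_{ij}$ of the $j$-th colour, so that each $w_{ij}$ is available to $s_i$ and to $w_{i1}, \dots, w_{i,j-1}$.
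The $k-1$ cliques on $\{\rho, s_i, w_{i1}, \dots, w_{i,k-2}\}$ become finished,
and we kill the chosen blocks and the tracks that contain edges of these cliques other than the $\rho s_i$.

The first stage kills only tracks and blocks with one vertex in $R$, so it adds to $L$ no edge inside $R$.
In the second stage the finished cliques cover all the edges at $\rho$ of the killed blocks, so no edge meeting $R$ is added.
The third stage kills only tracks, so it adds no edge meeting $R$ and no edge inside a cell.
Hence the stages achieve their purpose, provided that the choices can be made.

A stage has at most $\kappa^2\lambda v$ rounds, and each round kills at most $k^3$ pieces.
The sum of the loads is therefore never more than $\lambda v + \kappa^2\lambda v k^3 m \le \kappa^3\lambda v$.
So there are at most $v/\kappa^7$ heavy cells, containing at most $v/\kappa^5$ vertices.
The vertices chosen in a round are not in heavy cells.
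It follows that the load of a heavy cell can increase only in a round where the cell contains an anchor,
and there are at most $2\kappa^4\lambda$ such rounds.
Thus no load ever exceeds $\kappa^{10}\lambda + k^3 + 2k^3\kappa^4\lambda \le \kappa^{11}\lambda \le \kappa^{38}\Delta$.

A vertex that is not available to $x$ is $x$ itself, or is joined to $x$ in $L_0$, or is in a dead piece through $x$,
or is in a piece through $x$ that meets a heavy cell other than $C_x$.
By ($**$) there are at most $v/\kappa^5$ pieces of the last kind.
So the number of vertices not available to $x$ is at most
\[ 1 + \kappa^3\Delta + \kappa^2 \cdot \kappa^{38}\Delta + \kappa^2 \cdot v/\kappa^5 \le v/\kappa^2. \]
Since $N > (k^3+1)v/\kappa^2$, the choices in the first and third stages are possible.
In the second stage, at least $(N - v/\kappa^2)/(k-1)$ blocks of the required colour are usable at $\rho$.
They are disjoint apart from $\rho$, so the availability conditions exclude at most $k^2 v/\kappa^2$ of them, and a choice remains.

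\medskip\noindent{\bf Step 4: absorption.}
Now $L$ is a divisible graph on $W$ with no edge inside a cell or in a live track.
Its degrees and all the loads are at most $\delta = \kappa^{41}\Delta = v/\kappa^9 \le M/\kappa^7$.
Lemma~\ref{lem:absorb} decomposes the union of $L$ and the live tracks.
Together with the live blocks and the finished cliques, this gives a decomposition of $G$.
For Steiner systems take $G = K_v$.
\end{proof}

\section{Arbitrary block size}\label{sec:general}
Let $c = n_0^{200}$, an absolute constant, so that $\kappa^{200} = \max(k^{3000}, c)$.

\begin{theorem}\label{thm:main}
Let $k \ge 3$, let $r \ge \max(k^{3000}, c)$ be admissible, and let $D$ be a graph on $v = (k-1)r + k + 1$ vertices.
Then $D$ is the deficiency graph of a $\PENT(k,r)$ if and only if $D$ is $k$-regular and each of its components
either is $K_{k,k}$ or has girth at least $5$.
\end{theorem}
\begin{proof}
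Necessity is Lemma~\ref{lem:def}.
Conversely, the complement of $D$ is $(k-1)r$-regular and has $\binom{k}{2}vr/k$ edges.
Since $vr \equiv r(1-r) \equiv 0 \pmod k$, it is divisible.
The neighbourhoods in $D$ are independent sets, and two of them either coincide or share at most one vertex.
So the distinct neighbourhoods are the vertex sets of edge-disjoint cliques in the complement of $D$.
Removing these cliques leaves a divisible graph $G$ whose complement has maximum degree at most $k + k(k-1) = k^2 \le v/\kappa^{50}$.

Decompose $G$ by Theorem~\ref{thm:dense}, and take as lines the blocks of the decomposition and the distinct neighbourhoods in $D$.
Each point is on $r$ lines, and the points not collinear with it form its neighbourhood in $D$, which is a line.
\end{proof}

To apply the theorem we need suitable graphs of every large order.
The following switching argument is in the spirit of Erd\H{o}s \& Sachs \cite{ES}.

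\begin{lemma}\label{lem:graphs}
If $n > 2k^3$ and $kn$ is even, there is a connected $k$-regular graph on $n$ vertices with girth at least $5$.
\end{lemma}
\begin{proof}
Fix an $n$-cycle $H$. Some $k$-regular graph on the same vertices contains $H$, for instance a circulant.
Choose one with the fewest cycles of length at most 4.
If it has such a cycle, let $xy$ be an edge of that cycle that is not in $H$.
At most $k^3$ vertices are within distance 3 of any vertex, and the edges outside $H$ form a $(k-2)$-regular graph.
As $n > 2k^3$, there is an edge $x'y'$ outside $H$ with $x'$ at distance at least 4 from $x$ and $y'$ at distance at least 4 from $y$.
Replace $xy$ and $x'y'$ by $xx'$ and $yy'$.
A new cycle of length at most 4 would have to contain both new edges, and hence also $xy$ or $x'y$.
Neither is an edge, so the number of short cycles has decreased, a contradiction.
\end{proof}

\begin{theorem}\label{thm:olp}
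Let $k \ge 3$, let $r \ge \max(k^{3000}, c)$ be admissible, and let $v = (k-1)r + k + 1$.

$\mathrm{(i)}$ There is a $\PENT(k,r)$ whose deficiency graph is connected and has girth at least $5$.

$\mathrm{(ii)}$ There is a $\PENT(k,r)$ with exactly $j \ge 0$ opposite line pairs if and only if $v = 2kj$ or
there is a $k$-regular graph of girth at least $5$ on $v - 2kj$ vertices.
In particular, there is one for every $j$ with $0 \le j < v/(2k) - k^2$.
\end{theorem}
\begin{proof}
If $k$ is odd, then $v$ is even. Now combine Lemma~\ref{lem:def}, Theorem~\ref{thm:main} and Lemma~\ref{lem:graphs}.
\end{proof}

The same method applies to the generalized pentagonal geometries $\PENT(k,r,w)$ of \cite{FR1}, in which the points not collinear with
a given point carry an $S(2,k,w)$ whose blocks are lines.

\begin{theorem}\label{thm:generalized}
Suppose that $w \ge k$, that an $S(2,k,w)$ exists, and that $k$ divides $vr$, where $v = (k-1)r + w + 1$.
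If $v \ge \max(\kappa^{200}, \kappa^{50}w^2)$, then every $w$-regular graph $D$ on $v$ vertices with girth at least $5$
is the deficiency graph of a $\PENT(k,r,w)$.
\end{theorem}
\begin{proof}
Place an $S(2,k,w)$ on each neighbourhood in $D$ and argue as in Theorem~\ref{thm:main}.
The complement of $G$ now has degree $w^2$.
\end{proof}
For fixed $k$ the order $w^2$ is best possible, since $D$ must have at least $w^2 + 1$ vertices.

We have made no attempt to minimize the exponent 3000, and we do not know its correct value.
The bound is much too large to decide the small cases that are left open for $k = 4$ and $k = 5$ in \cite{F,FGS,FR2}.
An exact result like Theorem~\ref{thm:three} for $k = 4$ remains an open problem.

\end{document}
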